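\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ee}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\bW}{\mathbf W}
\newcommand{\wh}{\widehat}

\title{Sharper Roth-type theorems in $K_{s,t}$-free sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $K_{s,t}$-free subset of $[N]$ avoiding a fixed translation-invariant equation in $k\ge5$ variables has size $O(t^{1/s}N^{1-1/s}\exp(-(\log\log N)^{1/3-\ee}))$, uniformly in $t$. Four variables suffice when $s\ge4$. For $k\ge k_0(\ee)$ the exponent $1/3$ becomes $1/2$, and a construction with $s=2$ shows that no bound uniform in $t$ can have a larger exponent. The previous exponent was $1/7$.

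The main ingredient is a new counting theorem for dense sets. It also shows that the exponent in Behrend's construction is asymptotically sharp as the number of variables grows.
\end{abstract}
\maketitle

\section{Introduction}

By the theorem of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}, an $n$-vertex graph without a copy of $K_{s,t}$, where $2\le s\le t$, has $O_s(t^{1/s}n^{2-1/s})$ edges. The additive counterpart of such a graph is a \emph{$K_{s,t}$-free set}: a set $A\subseteq[N]$ that contains no sumset $B+C$ with $|B|=s$ and $|C|=t$. Such a set has size $O_s(t^{1/s}N^{1-1/s})$, and the case $s=t=2$ is that of Sidon sets.

We ask how much smaller $A$ must be if it also avoids an equation
\begin{equation}\label{eq}
a_1x_1+\dots+a_kx_k=0,\qquad a_i\in\Z\setminus\{0\},\quad a_1+\dots+a_k=0.
\end{equation}
For Sidon sets, Conlon, Fox, Sudakov and Zhao \cite{CFSZ} obtained $|A|=o(\sqrt N)$ when $k=5$. Prendiville \cite{Pre} gave an effective bound for all $k\ge5$, which Ko\'sciuszko \cite{K1} improved. Jing, Pohoata and Xu \cite{JPX} treated all fixed $s,t$, proving for $k\ge5$ that
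\[
|A|\ll N^{1-1/s}\exp\bigl(-c(\log\log N)^{1/7}\bigr).
\]
See Tung \cite{Tung} for the related problem in $B_h$ sets.

\subsection*{Our results}
Given $\ee>0$, let $k_0(\ee)$ be a sufficiently large constant, and put
\[
\theta=\begin{cases}1/3,&k<k_0(\ee),\\ 1/2,&k\ge k_0(\ee).\end{cases}
\]

\begin{theorem}\label{main}
Let $\ee>0$ and $2\le s\le t$. Suppose that $k\ge5$, or that $k=4$ and $s\ge4$. If $A\subseteq[N]$ is $K_{s,t}$-free and has no solution to \eqref{eq} in distinct variables, then
\[
|A|\ll_{\ee,s,a_i}t^{1/s}N^{1-1/s}\exp\bigl(-(\log\log N)^{\theta-\ee}\bigr).
\]
\end{theorem}

The implied constant does not depend on $t$. In a bound with this uniformity, the double logarithm cannot be avoided and the exponent cannot exceed $1/2$.

\begin{theorem}\label{lower}
Let $k\ge3$ and $a_1,\dots,a_{k-1}>0$. For large $N$ and every integer $t\in[\log N,\sqrt N]$, there is a $K_{2,t}$-free set $A\subseteq[N]$ in which \eqref{eq} has only constant solutions, with
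\[
|A|\ge\sqrt{tN}\exp\bigl(-O_{a_i}((\log\log N)^{1/2})\bigr).
\]
\end{theorem}

We do not determine the best exponent for a given $k$. Nor do we have a matching construction for \emph{fixed} $t$, where the truth could be smaller. As for the range of $k$, Theorem~\ref{main} fails for $(s,k)=(2,4)$ because of the Sidon equation. The cases $(s,k)=(3,4)$ and $k=3$, $s\ge4$ are left open.

\subsection*{Dense sets}
The improved exponent comes from the following theorem.

\begin{theorem}\label{dense}
Let $\ee>0$ and $k\ge4$, let $L$ be sufficiently large in terms of $\ee$ and the $a_i$, and let $q$ be a prime dividing no $a_i$. Every $S\subseteq\Z/q\Z$ with $|S|\ge e^{-L}q$ contains at least $\exp(-L^{1/\theta+\ee})q^{k-1}$ solutions to \eqref{eq}.
\end{theorem}

This replaces $L^7$ in Ko\'sciuszko's counting theorem \cite{K1} by $L^{3+\ee}$, or by $L^{2+\ee}$ for long equations. Only $O(q^{k-2})$ solutions have a repeated variable. Hence a subset of $[N]$ with no solution in distinct variables has size
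\[
O\bigl(N\exp(-(\log N)^{\theta-\ee})\bigr).
\]
For comparison, Schoen and Sisask \cite{SS} obtained the exponent $1/7$ for four variables. Exponents close to $1/6$ are due to Ko\'sciuszko \cite{K2} for long equations and to Raghavan \cite{R2} for three-term progressions. Behrend's construction \cite{Beh} rules out exponents above $1/2$.

Recently Fei \cite{Fei} and Hosseini, Kelley and Lovett \cite{HKL} lowered the rank in Sanders's Bogolyubov theorem \cite{San} from $O(L^4)$ to $O(L^3)$. Over $\mathbb F_2^n$, the paper \cite{HKL} reaches $O(L^2)$ with eight summands. The Bohr set produced by our whole density increment argument has rank $L^{2+\ee}$, or $L^{1+\ee}$ for long equations.

\subsection*{Proof ideas}\ \par
\noindent{\bf (1) Transference.}
We use $K_{s,t}$-freeness only to bound the number of representations of a nonzero difference. This gives an $L^2$ dense model of the kind used by Helfgott and de Roton \cite{HdR} and Prendiville \cite{Pre}. For $k=4$ we also need a restriction estimate below the fourth moment. We get it by comparing consecutive moments of the large spectrum, using positivity in a way reminiscent of the Schur product arguments of \cite{JMTZ}.

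\smallskip\noindent{\bf (2) Covering the spectrum.}
Roughly, we show that a polynomial proportion of the large spectrum of a set of density $e^{-p}$ lies in a progression of rank $p^{1+\ee}$. The starting point is Shkredov's observation \cite{Shk} that spectra have large additive energies. We then repeatedly reduce the number of values taken by linear forms on the tuples counted by such an energy. Each step uses a Freiman-type lemma, proved by minimizing an entropy functional. That strategy is due to Gowers, Green, Manners and Tao \cite{GGMT}. The lemma is closely related to Raghavan's Freiman--Ruzsa theorem \cite{R1}, but we need a polynomial loss in size and must work modulo a given progression.

\smallskip\noindent{\bf (3) Dense counting.}
As in Kelley and Meka \cite{KM}, we pass to a Bohr set on which no efficient density increment remains. We then show that both halves of the equation are nearly equidistributed. This uses the sampling method of Croot and Sisask \cite{CS} as in \cite{San,SS}, with (2) replacing Chang's lemma \cite{Cha} at all but the last step.

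\subsection*{Notation}
Throughout, $q$ is prime, $G=\Z/q\Z$, $e_q(x)=e^{2\pi ix/q}$, and $\|x\|$ is the distance from $x/q$ to $\Z$. A \emph{measure} is a probability measure. Convolutions, norms and inner products use counting measure, while $\E_x$ is the uniform average. We write $\tilde f(x)=f(-x)$, $\wh f(\xi)=\sum_xf(x)e_q(-\xi x)$, and
\[
T(f)=q\sum_{a_1x_1+\dots+a_kx_k=0}\ \prod_if(x_i)=\sum_\xi\prod_i\wh f(a_i\xi).
\]
The number of pairs in $A$ with difference $h$ is $r_A(h)$. Entropy $H$ and mutual information $I$ use natural logarithms. The Bohr sets $B(\Gamma,\delta)=\{x:\|\gamma x\|<\delta\text{ for all }\gamma\in\Gamma\}$ satisfy \cite[Lemma 4.20]{TV}
\begin{equation}\label{bohr}
|B(\Gamma,\delta)|\ge\delta^{|\Gamma|}q\quad(\delta\le1),\qquad |B(\Gamma,2\delta)|\le4^{|\Gamma|}|B(\Gamma,\delta)|.
\end{equation}

\section{$K_{s,t}$-free sets and Fourier moments}

\begin{lemma}\label{codeg}
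If $A\subseteq[N]$ is $K_{s,t}$-free and $|A|\ge2s$, then $r_A(h)\le t(4N/|A|)^{s-2}$ for all $h\ne0$.
\end{lemma}
\begin{proof}
Count the tuples $(x,h_3,\dots,h_s)$ for which $x,x+h,x+h_3,\dots,x+h_s$ are distinct elements of $A$. There are at least $r_A(h)(|A|/2)^{s-2}$ of them. There are at most $(2N)^{s-2}$ choices of the $h_i$, and each admits fewer than $t$ values of $x$.
\end{proof}

For $A\subseteq G$ with $|A|\ge2$, put $\mu=1_A/|A|$ and $F=q\,\mu*\tilde\mu=qr_A/|A|^2$. For $K\ge1$, call $A$ \emph{$K$-flat} if $F(h)\le K$ for every $h\ne0$. Taking $h\in A-A$ shows that then $q/|A|^2\le K$, so
\begin{equation}\label{L4}
\sum_\xi|\wh\mu(\xi)|^4=\E_hF(h)^2\le K+q/|A|^2\le2K.
\end{equation}

\begin{lemma}\label{restr}
Let $A$ be $K$-flat. Suppose that $k\ge5$, or that $k=4$ and $|A|\ge q^{7/10}$. Then for $0<\eta<1$,
\[
\sum_{|\wh\mu(\xi)|\le\eta}|\wh\mu(\xi)|^k\ll K\eta^{1/15}.
\]
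\end{lemma}
\begin{proof}
For $k\ge5$ this follows from \eqref{L4}. For $k=4$, let $\Delta=\{\xi:|\wh\mu(\xi)|\ge\eta\}$. By dyadic summation it is enough to prove $\eta^4|\Delta|\le2K\eta^{1/15}$ for all $\eta$. This is trivial for $\eta<1/q$, so assume $\eta\ge1/q$.

Put $\alpha=|A|/q$, $W(x)=\E_{\xi\in\Delta}e_q(\xi x)$ and $m_j=\E_xW(x)^j$, where $j$ is even. The function $W$ is real. Choose $|c_\xi|=1$ so that $V(x)=\E_{\xi\in\Delta}c_\xi e_q(\xi x)$ satisfies $\E_\mu V\ge\eta$. Expanding the $j$-th moment gives
\[
m_j\ge\E_x|V(x)|^j\ge\alpha\E_\mu|V|^j\ge\alpha\eta^j.
\]
Both $F-\eta^2|\Delta|W$ and $W^{j-1}$ have nonnegative Fourier coefficients. Together with flatness and H\"older's inequality, this gives
\[
\eta^2|\Delta|m_j\le\E_xF(x)W(x)^{j-1}\le Km_j^{1-1/j}+1/|A|.
\]
Therefore
\[
\eta^4|\Delta|\le K\eta\alpha^{-1/j}+\eta^{2-j}/(\alpha^2q).
\]
Take the least even $j$ with $\eta^j\le q^{-1/3}$. Then $\alpha^{-1/j}\le\eta^{-9/10}$ and $\eta^{2-j}\le q^{1/3}$, while $\alpha^2q\ge q^{2/5}$. The right side is at most $K\eta^{1/10}+q^{-1/15}\le2K\eta^{1/15}$.
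\end{proof}

\section{A dense model theorem}

\begin{lemma}\label{model}
Under the hypotheses of Lemma~\ref{restr}, suppose that $q$ divides no $a_i$ and that $|A|\ge\eta^{-2K/\eta^4}$. Then there is a measure $f$ with
\[
q\|f\|_2^2\le2K,\qquad |T(f)-T(\mu)|\ll_kK\eta^{1/(15k)}.
\]
\end{lemma}
\begin{proof}
Let $B=B(\Delta,\eta)$, with $\Delta$ as above. By \eqref{L4} we have $|\Delta|\le2K/\eta^4$, so $|B|\ge q/|A|$. Put $\mu_B=1_B/|B|$ and $f=\mu*\mu_B$. Then
\[
q\|f\|_2^2=\langle F,\mu_B*\mu_B\rangle\le K+q/(|A||B|)\le2K.
\]
On $\Delta$ we have $|1-\wh{\mu_B}|\le2\pi\eta$. Hence \eqref{L4} and Lemma~\ref{restr} give $\|\wh\mu-\wh f\|_k^k\ll_kK\eta^{1/15}$. Since $|\wh f|\le|\wh\mu|$, telescoping and H\"older's inequality yield
\[
|T(f)-T(\mu)|\le k\|\wh\mu-\wh f\|_k\|\wh\mu\|_k^{k-1}\ll_kK\eta^{1/(15k)}.\qedhere
\]
\end{proof}

\section{Covering by progressions}

A \emph{progression} of rank $d$ is a set $P=\{\sum_{i\le d}n_i\gamma_i:|n_i|\le w_i\}\subseteq G$, with positive integer widths $w_i$. It need not be proper. We write $mP$ for its $m$-fold sumset. For a list $\Lambda$, let $\langle\Lambda\rangle$ be the set of its combinations with coefficients in $\{0,\pm1\}$. An \emph{$(r,m)$-enlargement} of $P$ is a progression $m'(P+\langle\Lambda\rangle)$ with $|\Lambda|\le r$ and $1\le m'\le m$. An $(r_1,m_1)$-enlargement of an $(r_2,m_2)$-enlargement lies in an $(r_1+r_2,m_1m_2)$-enlargement.

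A set is \emph{$P$-separated} if no difference of two distinct elements lies in $P$. Every set is covered by the translates of $P$ centred at a maximal $P$-separated subset.

Let $U^{(m)}=\sum n_i\gamma_i$, where the $n_i$ are independent and uniform on $[-mw_i,mw_i]\cap\Z$. If $Y$ is independent of $U^{(m)}$ and takes values in a translate of $jP$, then
\begin{equation}\label{noise}
I(Y;Y+U^{(m)})\le dj/m.
\end{equation}
Indeed, lift $Y$ to $\Z^d$. There the information is at most $\sum_i\log\frac{2(m+j)w_i+1}{2mw_i+1}$, and projecting cannot increase it.

\begin{lemma}\label{freiman}
For every $\ee\in(0,1)$ there is $\eta\in(0,1/100)$ such that the following holds for all sufficiently large $\kappa$. Let $d\ge\kappa$ be an integer and let $P$ have rank at most $d$. Let $\cA,\cB$ be $2dP$-separated sets of size at most $e^\kappa$, and let $|\cC|\le e^{(1+\eta)\kappa}$. Suppose that $a+b\in\cC+7P$ for at least $e^{(2-4\eta)\kappa}$ pairs $(a,b)\in\cA\times\cB$. Then a translate of some $(\kappa^{1+\ee},d^6)$-enlargement of $P$ contains at least $e^{\kappa/4}$ elements of $\cA$.
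\end{lemma}
\begin{proof}
Fix an integer $r\ge4$ with $r\le(r/2)^{1+\ee/2}$, and take $\eta$ small in terms of $r$.

\emph{Step 1: a small $r$-fold sum.}
View the given pairs as a bipartite graph, and label each edge $ab$ by some $c\in\cC$ with $a+b\in c+7P$. We use the Balog--Szemer\'edi--Gowers path lemma \cite[Corollary 6.20]{TV}: in a bipartite graph of density at least $\delta$ on $\cA\times\cB$, there are subsets $\cA',\cB'$ of relative size $\gg\delta$ such that every pair in $\cA'\times\cB'$ is joined by $\gg\delta^5|\cA||\cB|$ paths of length three. Here $\delta=e^{-4\eta\kappa}$ and $|\cA|,|\cB|\ge\delta e^\kappa$.

A path from $a$ to $b$ with labels $c_1,c_2,c_3$ gives $a+b\in c_1-c_2+c_3+21P$. By separation, the labels and endpoints determine the path. Counting triples of labels, we find that a $42P$-separated subset of $\cA'+\cB'$ has size at most $e^{(1+O(\eta))\kappa}$. So that many translates of $42P$ cover $\cA'+\cB'$.

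Let $X,Y$ be uniform on $\cA',\cB'$ and let $U=U^{(d)}$, all independent. Separation and \eqref{noise} give, respectively,
\[
H(Y+U)=H(U)+\log|\cB'|,\qquad H(X+Y+U)\le H(U)+(1+O(\eta))\kappa.
\]
Thus adding $X$ raises the entropy of $Y+U$ by $O(\eta\kappa)$. By data processing, each further independent copy of $X$ raises it by no more. For $Z=X_1+\dots+X_r$ and small $\eta$ we obtain
\begin{equation}\label{rfold}
H(Z+U)-H(U)\le1.1\kappa,\qquad H(X)\ge0.9\kappa.
\end{equation}

\emph{Step 2: conditioning.}
For a finitely valued random variable $W$ coupled with $X$, take independent copies $(X_i,W_i)$, independent of $U$, and set
\[
\Phi(W)=H(Z+U\mid W_1,\dots,W_r)-H(U)-2H(X\mid W).
\]
We have $\Phi(W)\ge-2H(X\mid W)$. Fix $W$ with $\Phi(W)$ within $1/d$ of the infimum. Comparing with constant $W$ and using \eqref{rfold} gives $H(X\mid W)\ge\kappa/3$.

Let $U_1,U_2,\dots$ be further independent copies of $U^{(d^3)}$, and put
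\[
V_m=\sum_{i\le m}(X_i+U_i),\qquad \iota(m)=I(X_1;V_m\mid W_1,\dots,W_m).
\]
The function $\iota$ is nonincreasing and $\iota(1)\le\kappa$. We claim that
\begin{equation}\label{decay}
r\iota(rm)\le2\iota(m)+2/d.
\end{equation}
Regard $W'=(W_1,\dots,W_m,V_m)$ as coupled with $X_1$. Then $H(X_1\mid W')=H(X\mid W)-\iota(m)$. Take $r$ independent copies of this construction. Let $Z$ be the sum of the $r$ copies of $X_1$, let $V$ be the sum of the copies of $V_m$, and let $\bW$ list all $rm$ copies of $W$. Passing from $W$ to $W'$ lowers the first term of $\Phi$ by at least
\[
I(Z+U;V\mid\bW)\ge I(Z;V\mid\bW)-I(Z;V\mid Z+U,\bW).
\]
Given $\bW$, the $r$ summands of $Z$ are independent, and $V$ depends on them only through $Z$. Hence $I(Z;V\mid\bW)\ge r\iota(rm)$. Given $Z+U$ and $\bW$, the variable $Z$ lies in a translate of $dP$, so the last term is at most $1/d$ by \eqref{noise}. Thus
\[
\Phi(W)-1/d\le\Phi(W')\le\Phi(W)-r\iota(rm)+1/d+2\iota(m),
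\]
which proves \eqref{decay}.

By induction, $\iota(r^j)\le(2/r)^j\kappa+1/d$. Let $J$ be least with $(r/2)^J\ge200r\kappa$, and put $n=r^J-1$. Then $n\le\kappa^{1+\ee}$. The chain rule and data processing give
\begin{equation}\label{info}
I(X_1,\dots,X_n;V_n\mid W_1,\dots,W_n)\le\sum_{m\le n}\iota(m)\le r2^J\kappa+\frac nd\le\frac n{100}.
\end{equation}

\emph{Step 3: the generators.}
Generate $X_i$ by drawing $X_i^0,X_i^1$ independently given $W_i$, and selecting $X_i=X_i^{b_i}$ with a fair bit $b_i$. Put $\lambda_i=X_i^0-X_i^1$. Call $i$ \emph{new} if $\lambda_i\notin\langle\lambda_1,\dots,\lambda_{i-1}\rangle+2nd^3P$.

Given all the pairs and the bits at the other indices, $V_n$ determines the bits at the new indices. To see this, consider the largest index at which two candidates differ. So the left side of \eqref{info} is at least $\log2$ times the expected number of new indices, and some index is new with probability at most $1/50$. Fixing the earlier $\lambda_i$ suitably, we find a $(\kappa^{1+\ee},d^6)$-enlargement $Q$ with $\P(X^0-X^1\notin Q)\le1/50$. Finally,
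\[
\kappa/3\le H(X^0\mid W,X^1)\le\log2+\kappa/50+\log\max_z|\cA\cap(z+Q)|.\qedhere
\]
\end{proof}

We now pass from concentration of a sum to concentration of one summand.

\begin{theorem}\label{cover}
For every $\ee\in(0,1)$ there is $C$ with the following property. Let $X_1,\dots,X_n$ be independent and identically distributed in $G$, let $P$ have rank $d_0$, and let $p\ge2$. If $\P(X_1+\dots+X_n\in z+P)\ge e^{-p}$ for some $z$, then
\[
\P(X_1\in z'+P')\ge\exp(-C(n+p/n))
\]
for some $z'$ and some $\bigl(Cp^{1+\ee},\exp(C\log^2(d_0+p))\bigr)$-enlargement $P'$ of $P$.
\end{theorem}
\begin{proof}
All constants depend only on $\ee$. If $n\ge p$, it suffices to fix $X_2,\dots,X_n$, so assume $n<p$. Give $G^n$ the law of $X=(X_1,\dots,X_n)$. Take $\eta$ from Lemma~\ref{freiman} and an integer $h$ with $(1+\eta)^h>h+1$.

We maintain a set $\Omega\subseteq G^n$ and a progression, still called $P$. Write $c\cdot\Omega=\{\sum c_lx_l:x\in\Omega\}$. Let $e^{\kappa_i}$ be the least number such that each set $c\cdot\Omega$ with $c\in\{0,\dots,2^i\}^n$ can be covered by that many translates of $4^iP$. Expanding $c$ in binary shows that $\kappa_i\le(i+1)\kappa_0$. Our potential is
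\[
\Psi=\kappa_0+\dots+\kappa_h\le(h+1)^2\kappa_0.
\]

\emph{The initial state.}
For $c\in\{0,1\}^n$, call $u$ popular if $\P(u+(\mathbf1-c)\cdot X\in z+P)\ge2^{-n-1}e^{-p}$. A $2P$-separated set of popular values has size at most $2^{n+1}e^p$. Let $\Omega$ consist of those $x$ with $\sum x_l\in z+P$ for which $c\cdot x$ is popular for every $c$. Then $\P(\Omega)\ge e^{-p}/2$. After replacing $P$ by $2P$, we have $\Psi=O(p)$.

\emph{Claim.} Suppose that $\kappa_0\ge C_1n$, with $C_1$ large, and that the integer $d$ is at least $\Psi$ and the rank of $P$. Then we can multiply $\Psi$ by at most $1-\eta/(h+1)^2$, by passing to a subset of $\Omega$ of probability at least $e^{-2\Psi}\P(\Omega)$ and to a $(\Psi^{1+\ee},d^7)$-enlargement of $P$.

Assuming the claim, apply it until $\kappa_0<C_1n$. Since $\Psi$ decays geometrically, there are $O(\log p)$ steps, the rank grows by $O(p^{1+\ee})$, and at the end $\P(\Omega)\ge e^{-O(p)}$. We may take $d=O((d_0+p)^2)$ throughout. Some coordinate projection of $\Omega$ then has probability at least $e^{-O(p/n)}$. It is covered by $e^{C_1n}$ translates of the final progression, and the theorem follows.

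\emph{Proof of the claim.}
Let $i$ be least with $\kappa_{i+1}\le(1+\eta)\kappa_i$. Then $i<h$ and $\kappa:=\kappa_i\ge\kappa_0$. Put $Q=4^iP$ and $\cV=\{0,\dots,2^i\}^n$, so that $|\cV|\le e^{\eta\kappa/2}$. No $\kappa_l$ increases when $\Omega$ shrinks or $P$ grows. It therefore suffices to find $\Omega'\subseteq\Omega$ with $\P(\Omega')\ge e^{-2\kappa}\P(\Omega)$, and a $(\kappa^{1+\ee},3d^6)$-enlargement $Q'$ of $Q$, such that
\begin{equation}\label{goal}
c\cdot\Omega'\text{ is covered by at most $e^{(1-\eta)\kappa}$ translates of $Q'$, for each }c\in\cV.
\end{equation}
Suppose that no such pair exists.

For $c\in\cV$, choose $S_c$ with $|S_c|\le e^\kappa$ and $c\cdot\Omega\subseteq S_c+Q$. Starting from $\Omega$, repeatedly delete any nonempty slice $\{x:c\cdot x\in v+Q\}$ of the remaining set, with $v\in S_c$, whose probability is below $e^{-2\kappa}\P(\Omega)$. There are at most $|\cV|e^\kappa$ deletions, so the resulting set $\Omega^*$ has probability at least $\P(\Omega)/2$.

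Since \eqref{goal} fails for $\Omega^*$, some $c\cdot\Omega^*$ contains a $2dQ$-separated set $\cA$ with $e^{(1-\eta)\kappa}<|\cA|\le e^\kappa$. Fix this $c$. For $u\in\cA$, the set
\[
\Omega_u=\{x\in\Omega^*:c\cdot x\in u+2Q\}
\]
contains a nonempty slice of $\Omega^*$, so $\P(\Omega_u)\ge e^{-2\kappa}\P(\Omega)$.

For each $c'\in\cV$, form a bipartite graph on $\cA\times S_{c'}$ by joining $u$ to $v$ if $c'\cdot\Omega_u$ meets $v+Q$. Cover $(c+c')\cdot\Omega$ by $\cC_{c'}+4Q$, with $|\cC_{c'}|\le e^{\kappa_{i+1}}\le e^{(1+\eta)\kappa}$. Every edge satisfies
\begin{equation}\label{edge}
u+v\in\cC_{c'}+7Q.
\end{equation}
Since \eqref{goal} fails for $\Omega_u$, each $u$ has, in one of these graphs, a $4dQ$-separated set of more than $e^{(1-\eta)\kappa}$ neighbours.

Call $v\in S_{c'}$ crowded if $|S_{c'}\cap(v+2dQ)|>2e^{\eta\kappa}$. A $4dQ$-separated set has at most $e^{(1-\eta)\kappa}/2$ crowded points. The uncrowded points of $S_{c'}$ can be split greedily into at most $2e^{\eta\kappa}$ classes, each $2dQ$-separated. So, for some $c'$, some class $\cB$ receives at least
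\[
\frac{e^{(2-2\eta)\kappa}}{4|\cV|e^{\eta\kappa}}\ge e^{(2-4\eta)\kappa}
\]
edges. Lemma~\ref{freiman} gives a $(\kappa^{1+\ee},d^6)$-enlargement $Q_1$ of $Q$ and a set $\cA_0\subseteq\cA\cap(z_1+Q_1)$ with $|\cA_0|\ge e^{\kappa/4}$.

Now let $c'$ be arbitrary, and call $v\in S_{c'}$ heavy if it has at least $e^{\kappa/8}$ neighbours in $\cA_0$. For heavy $v$, the separation of $\cA$ and \eqref{edge} show that $v+z_1+Q_1+7Q$ contains at least $e^{\kappa/8}$ points of $\cC_{c'}$. Hence the heavy points are covered by $e^{(7/8+\eta)\kappa}$ translates of $2Q_1+14Q$.

In all the graphs together, at most $|\cV|e^{9\kappa/8}$ edges join $\cA_0$ to points that are not heavy. Some $u\in\cA_0$ lies on at most $|\cV|e^{7\kappa/8}$ of them. For this $u$ and every $c'$, the set $c'\cdot\Omega_u$ is covered by $2e^{(7/8+\eta)\kappa}$ translates of $3Q_1$. Thus \eqref{goal} holds, a contradiction.
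\end{proof}

\section{Counting lemmas}

In this section $k\ge4$, $0<\ee\le1/100$, and $L$ is large in terms of $\ee$ and the $a_i$. The notation $o(1)$ refers to $L\to\infty$. Put $M=\lceil\exp(L^{6\ee})\rceil$, and let $R\in[1,L^{3/2}]$ be a parameter.

We work with exponential weights in place of Bohr sets. A \emph{gauge} $(\Gamma,w)$, with $\emptyset\ne\Gamma\subseteq G$ and $w$ a positive integer, is the function $\rho(x)=w\max_{\gamma\in\Gamma}\|\gamma x\|$. Its rank is $d=|\Gamma|$ and its weight is $w$. Let $\beta_\rho$ be the measure proportional to $e^{-\rho}$. Then
\begin{equation}\label{gauge}
\beta_\rho(x+y)\le e^{\rho(y)}\beta_\rho(x),\qquad \E_{\beta_\rho}e^{\rho/2}\le4^d,\qquad \beta_\rho\le ew^d/q.
\end{equation}
The first bound is the triangle inequality. The others follow from \eqref{bohr} and $\sum_xe^{-\rho(x)}=\int_0^\infty e^{-y}|\{\rho<y\}|\,dy$. Let $\beta_\rho^*$ be $\beta_\rho$ conditioned on $\rho\le L^4$. If $d\le2L^3$, the discarded mass is at most $e^{-L^3}$.

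For the next four lemmas, fix $(\Gamma,w)$ with $|\Gamma|\le L^3$. For $1\le j\le k$, let $\rho_j$ be the gauge $(\Gamma,M^jw)$, with measures $\beta_j$ and $\beta_j^*$. For $|\Lambda|\le L^3$, let $\pi_\Lambda=\beta^*_\tau$, where $\tau=(\Gamma\cup\Lambda,M^{k+1}w)$.

For a measure $\nu$, put $D_j(\nu)=\log\sum_x\nu(x)^2/\beta_j(x)$. By Cauchy--Schwarz,
\begin{equation}\label{cs}
(\E_\nu|f|)^2\le e^{D_j(\nu)}\E_{\beta_j}|f|^2.
\end{equation}
Call a measure \emph{$j$-small} if $\rho_j\le L^{O(1)}/M$ on its support. Examples are $\pi_\Lambda$, measures supported on $\{\rho_{j'}\le L^4\}$ with $j'>j$, and convolutions of at most $L$ of these. If $\nu'$ is $j$-small, then pointwise
\begin{equation}\label{small}
\beta_j*\nu'=(1+O(M^{-1/2}))\beta_j,\qquad
\frac{\nu*\nu'}{\sqrt{\beta_j}}=(1+O(M^{-1/2}))\Bigl(\frac{\nu}{\sqrt{\beta_j}}*\nu'\Bigr).
\end{equation}
In particular $D_j(\nu*\nu')\le D_j(\nu)+o(1)$. Finally, a measure $\mu$ is \emph{spread at level $j$} if $D_j(\mu)\le L+2$ and
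\[
\mu*\pi_\Lambda\le\exp(1/100+|\Lambda|/R)\,\beta_j\qquad\text{whenever }|\Lambda|\le L^3.
\]

\begin{lemma}\label{spec}
There is $C=C(\ee)$ such that the following holds. Let $D_j(\nu)\le p$, where $1\le p\le L^{5/2}$, and let $g\ge1$. For every measure $\omega$ on $\{\xi:|\wh\nu(\xi)|\ge e^{-g}\}$, there is $\Lambda$ with
\[
|\Lambda|\le Cp^{1+\ee},\qquad \omega\bigl(\{|\wh{\pi_\Lambda}|\ge1/2\}\bigr)\ge\exp(-C(g+p^\ee)).
\]
\end{lemma}
\begin{proof}
Put $W=|\Gamma|M^jw$, and let $P$ be the progression generated by $\Gamma$ with all widths $2W$. We first majorize $\beta_j$ by a function with Fourier support in $P$.

Take the measure on $\Z^\Gamma$ proportional to $\prod_\gamma\max(W-|n_\gamma|,0)^2$, and let $\vartheta$ be its image under $n\mapsto\sum n_\gamma\gamma$. Then $\varphi=q^{-1}|\wh{\sqrt\vartheta}|^2$ is a measure, and $\wh\varphi$ is supported on $P$. Hellinger distance does not increase on taking images, so for $\gamma\in\Gamma$,
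\[
16\,\E_\varphi\|\gamma x\|^2\le\E_\varphi|1-e_q(\gamma x)|^2=\bigl\|\sqrt\vartheta-\sqrt\vartheta(\cdot+\gamma)\bigr\|_2^2\le3/W^2.
\]
Thus $\E_\varphi\rho_j\le1/2$. By \eqref{gauge} and Jensen's inequality, $\beta_j\le2\beta_j*\varphi$.

Choose $|c_\xi|=1$ so that $f(x)=\sum_\xi\omega(\xi)c_\xi e_q(\xi x)$ has $\E_\nu f\ge e^{-g}$. For independent $\xi_i,\xi_i'$ with law $\omega$, Jensen's inequality and \eqref{cs} give
\[
e^{-p-2gn}\le\E_{\beta_j}|f|^{2n}\le2\E_{\beta_j*\varphi}|f|^{2n}\le2\,\P\Bigl(\sum_{i\le n}(\xi_i-\xi_i')\in P\Bigr).
\]
So $\xi_1+\dots+\xi_n$ lies in some translate of $P$ with probability at least $e^{-p_0}$, where $p_0=p+2gn+1$.

If $g>p$, take $n=1$. Otherwise take $h=\lceil1/\ee\rceil$, $b=\lceil(p/g)^{1/h}\rceil\le2p^\ee$ and $n=b^h$, so that $p_0=O_\ee(p)$. Apply Theorem~\ref{cover} $h$ times, each time splitting the current sum into $b$ equal blocks. The successive exponents are $p_{i+1}=O_\ee(b+p_i/b)$. All are $O_\ee(p)$, and $p_h=O_\ee(g+p^\ee)$.

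In either case $\omega(z+P')\ge\exp(-O_\ee(g+p^\ee))$, where $P'=m(P+\langle\Lambda'\rangle)$, $|\Lambda'|=O_\ee(p^{1+\ee})$ and $m\le\exp(O_\ee(\log^2L))$. Put $\Lambda=\Lambda'\cup\{z\}$. For $\xi\in z+P'$ and $x$ in the support of $\pi_\Lambda$, we have $\|\xi x\|\le mL^{O(1)}/M=o(1)$. This proves the lemma.
\end{proof}

\begin{lemma}\label{smooth}
There is an integer $J=J(\ee)$ such that the following holds. Let $\mu$ be spread at level $j$, and let $1\le p\le L^{5/2}$. Let $\nu_1,\dots,\nu_J$ be $j$-small, with $D_{j_i}(\nu_i)\le p$ for some levels $j_i$. Then
\[
D_j(\mu*\nu_1*\dots*\nu_J)\le L^{3\ee}(1+p/R).
\]
\end{lemma}
\begin{proof}
Put $u=\mu/\sqrt{\beta_j}$. By spreadness and \eqref{small},
\[
\frac1q\sum_{|\wh{\pi_\Lambda}(\xi)|\ge1/2}|\wh u(\xi)|^2\le4\|u*\pi_\Lambda\|_2^2\le5e^{2|\Lambda|/R}.
\]
Apply Lemma~\ref{spec} with $\omega$ proportional to $|\wh u|^2$ on the relevant spectrum. For every $g\ge1$ this gives
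\[
\frac1q\sum_{|\wh{\nu_i}(\xi)|\ge e^{-g}}|\wh u(\xi)|^2\le5\exp(2Cp^{1+\ee}/R+Cp^\ee+Cg).
\]
Take $J\ge C+1$ and sum over the ranges $e^{-g}<|\wh{\nu_i}|\le e^{1-g}$, for $g=1,2,\dots$. We get
\[
\frac1q\sum_\xi|\wh u|^2|\wh{\nu_i}|^{2J}\le\exp\bigl(O_\ee(p^\ee(1+p/R))\bigr).
\]
Now use $\prod_i|\wh{\nu_i}|^2\le\frac1J\sum_i|\wh{\nu_i}|^{2J}$, Parseval's identity and \eqref{small}.
\end{proof}

The next lemma is Croot--Sisask sampling, adapted to our weights. Write $\lambda^{(n)}$ for the $n$-fold convolution of $\lambda*\tilde\lambda$.

\begin{lemma}\label{sample}
Let $D_1(\mu)\le\ell$ and $D_2(\nu)\le p$, with $\ell,p\ge1$. Let $f:G\to[0,1]$ and $0<\delta<1$, and suppose that $m=\lceil10p\delta^{-3}\rceil\le L^2$. There is a measure $\lambda\le e^{2m\ell}\beta_3$, supported on $\{\rho_3\le L^4\}$, such that
\[
|\langle f,\mu*\nu*\lambda^{(n)}\rangle-\langle f,\mu*\nu\rangle|\le3n\delta\qquad(n\le\sqrt L).
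\]
\end{lemma}
\begin{proof}
Put $g(y)=\E_{x\sim\mu}f(x+y)$, and $g_{\mathbf x}(y)=\frac1m\sum_if(x_i+y)$ for $\mathbf x\in G^m$. Call $\mathbf x$ good if $\beta_2(\{|g_{\mathbf x}-g|>\delta\})\le4e^{-2\delta^2m}$. By the inequalities of Hoeffding and Markov, the good tuples have $\mu^{\otimes m}$-measure at least $1/2$. By Cauchy--Schwarz, they have $\beta_1^{\otimes m}$-measure at least $e^{-m\ell}/4$.

Shifting all coordinates by $h$, where $\rho_3(h)\le L^4$, changes the latter measure by a factor $1+o(1)$. So there is $\mathbf x$ such that $X=\{h:\mathbf x+h\text{ is good}\}$ has $\beta_3^*(X)\ge e^{-m\ell}/5$. Let $\lambda$ be $\beta_3^*$ conditioned on $X$.

For $h,h'$ in the support of $\lambda$ we have $g_{\mathbf x+h}(y)=g_{\mathbf x+h'}(y+h-h')$. Hence $|g(y)-g(y+h-h')|\le2\delta$ outside a set of $\beta_2$-measure at most $9e^{-2\delta^2m}$. For $i<n$ we have $D_2(\nu*\lambda^{(i)})\le p+1$, so by \eqref{cs} this set has $\nu*\lambda^{(i)}$-measure at most $\delta$. Each convolution with $\lambda*\tilde\lambda$ therefore changes the inner product by at most $3\delta$.
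\end{proof}

\begin{lemma}\label{mix}
Let $\mu$ be spread at level $1$, and let $\nu$ be $1$-small with $D_2(\nu)\le p$. Suppose that $1\le p\le2L$ and $R\ge pL^{25\ee}$. Then $\mu*\nu$ is within $1/10$ of $\beta_1$ in total variation.
\end{lemma}
\begin{proof}
Fix $f:G\to[0,1]$. We must show that $\langle f,\mu*\nu\rangle\le\langle f,\beta_1\rangle+1/10$.

Start with $\mu'=\mu$ and $\ell=2L$. Suppose that $\mu'$ is the convolution of $\mu$ with a $1$-small measure, that $D_1(\mu')\le\ell$, and that $\ell\ge L^{5\ee}$. Apply Lemma~\ref{sample} to $\mu',\nu$ with $\delta=1/\log L$, and replace $\mu'$ by $\mu'*\lambda^{(J)}$. This changes $\langle f,\mu'*\nu\rangle$ by $o(1)$. By Lemma~\ref{smooth}, applied to $\mu$ and $J$ copies of $\lambda$, the new measure satisfies
\[
D_1(\mu')\le L^{3\ee}\bigl(1+O(p\ell\log^3L/R)\bigr)+o(1)\le\ell L^{-\ee}.
\]
After $O_\ee(1)$ steps we have $D_1(\mu')\le\ell$ with $\ell=L^{5\ee}$.

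Apply Lemma~\ref{sample} once more, with $\delta=L^{-6\ee}$ and $n=\lceil\ell\rceil$. We obtain $\lambda\le e^{p'}\beta_3$, with $p'=O(pL^{23\ee})=o(R)$, such that $\mu''=\mu'*\lambda^{(n)}$ satisfies
\begin{equation}\label{same}
\langle f,\mu''*\nu\rangle=\langle f,\mu*\nu\rangle+o(1).
\end{equation}

We next prove a local form of Chang's lemma by exponential approximation, following Lee \cite{Lee}. Start with $\psi=\beta_3$. While some $\xi$ has $|\wh\lambda(\xi)-\wh\psi(\xi)|\ge1/4$, choose $\phi(x)=\operatorname{Re}(c\,e_q(\xi x))$ with $|c|=1$ and $\E_\lambda\phi-\E_\psi\phi\ge1/4$. Replace $\psi$ by the measure proportional to $\psi e^{\phi/4}$. By Hoeffding's lemma, this lowers the relative entropy $\E_\lambda\log(\lambda/\psi)$ by at least $1/16-1/32$. So the process stops within $32p'$ steps.

Let $\Lambda$ be the set of frequencies used. On the support of $\pi_\Lambda$ we have $\|\psi-\psi(\cdot+h)\|_1\le L^{O(1)}/M$. If $|\wh\lambda(\xi)|\ge1/2$, then $|\wh\psi(\xi)|\ge1/4$, and it follows that $|1-\wh{\pi_\Lambda}(\xi)|\le M^{-1/2}$. At all other frequencies $|\wh{\lambda^{(n)}}|\le4^{-n}$. Since $\|\mu'/\sqrt{\beta_1}\|_2\le e^{\ell/2}$, Cauchy--Schwarz, \eqref{small} and Parseval's identity give
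\[
\|\mu''-\mu''*\pi_\Lambda\|_1\le\Bigl\|\frac{\mu''-\mu''*\pi_\Lambda}{\sqrt{\beta_1}}\Bigr\|_2\ll(M^{-1/2}+4^{-n})e^{\ell/2}=o(1).
\]
Finally, $\mu''*\pi_\Lambda*\nu$ is the convolution of $\mu*\pi_\Lambda$ with a $1$-small measure, and $|\Lambda|=o(R)$. It is therefore at most $e^{1/100+o(1)}\beta_1$ pointwise. With \eqref{same}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
Put $h=\lceil1/\ee\rceil$, and call the equation long if $k\ge2(J+1)^h+2$. Take $R=L^{30\ee}$ for long equations and $R=L^{1+26\ee}$ otherwise. We shall find $\exp(-O(RL^{2+6\ee}))q^{k-1}$ solutions. The theorem follows on rescaling $\ee$.

\emph{Choosing the gauge.}
For a gauge $\rho$, let $\alpha(\rho)=\max_y\beta_\rho(S-y)$. Choose $\sigma=(\Gamma_0,w_0)$ to maximize
\[
\log\alpha(\sigma)-\frac{|\Gamma_0|}R-\frac{\log w_0}{1000k^2\log M}.
\]
The gauge $(\{0\},1)$ gives at least $-L-1$. So a maximizer exists, and
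\[
\alpha:=\alpha(\sigma)\ge e^{-L-1},\qquad|\Gamma_0|\le2RL,\qquad\log w_0\ll L\log M.
\]
By maximality, every gauge $\rho$ of rank at most $|\Gamma_0|+r$ and weight at most $M^{k+2}w_0$ satisfies
\begin{equation}\label{max}
\alpha(\rho)\le\alpha\exp\bigl(1/(500k)+r/R\bigr).
\end{equation}
Put $a=|a_1\cdots a_k|$, $\Gamma=a^{-1}\Gamma_0$ and $w=aw_0$, and define $\rho_j,\beta_j,\pi_\Lambda$ as above. Then $\sigma(x/a_i)\le\rho_j(x)/M$ for all $i,j$. Note that dilating a gauge preserves its rank and weight.

\emph{Choosing the measures.}
Split the variables into two blocks of sizes $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$, and let $j(i)$ be the position of $i$ within its block. Set $\alpha_i(y)=\beta_{j(i)}(a_i(S-y))$. By \eqref{max}, $\alpha_i(y)\le\alpha e^{1/(500k)}$.

Let $y_0$ attain $\alpha(\sigma)$, and draw $y-y_0$ from $\beta_\sigma$. By \eqref{gauge}, each $\alpha_i(y)$ has mean at least $(1-o(1))\alpha$. Hence some $y$ has $\sum_i\alpha_i(y)\ge(k-o(1))\alpha$, and so $\alpha_i(y)\ge(1-1/400)\alpha$ for all $i$. Let $\mu_i$ be $\beta^*_{j(i)}$ conditioned on $S_i=a_i(S-y)$. Then
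\begin{equation}\label{mui}
\mu_i\le e^{1/300}\alpha^{-1}1_{S_i}\beta_{j(i)}.
\end{equation}
Consequently $D_{j(i)}(\mu_i)\le L+2$ and
\[
\mu_i*\pi_\Lambda(x)\le e^{1/300+o(1)}\alpha^{-1}\pi_\Lambda(x-S_i)\,\beta_{j(i)}(x).
\]
Bounding $\pi_\Lambda(x-S_i)$ by \eqref{max}, we see that $\mu_i$ is spread at level $j(i)$.

\emph{Equidistribution of each block.}
Label the measures of one block $\mu_1,\dots,\mu_b$ by their levels, and put $\nu=\mu_2*\dots*\mu_b$. This measure is $1$-small and $D_2(\nu)\le2L$. If the equation is not long, Lemma~\ref{mix} applies with $p=2L$.

For long equations, we claim that for $0\le n\le h$, every run $\mu_j*\dots*\mu_{j'}$ of at least $(J+1)^n$ consecutive factors satisfies
\[
D_j(\mu_j*\dots*\mu_{j'})\le\max(2L^{1-n\ee},L^{5\ee}).
\]
The case $n=0$ follows from \eqref{small}. For the inductive step, divide the factors after $\mu_j$ into $J$ runs of length at least $(J+1)^{n-1}$ and apply Lemma~\ref{smooth}. Taking $n=h$ gives $D_2(\nu)\le L^{5\ee}$, so Lemma~\ref{mix} again applies.

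\emph{Counting.}
The convolutions $\phi,\phi'$ of the two blocks are both within $1/10$ of the symmetric measure $\beta_1$. Thus $\sum_x\min(\phi(x),\phi'(-x))\ge4/5$, and Cauchy--Schwarz gives $\phi*\phi'(0)\ge1/(2q)$. By \eqref{gauge} and \eqref{mui}, each $\mu_i$ is at most $\exp(O(RL^2\log M))/q$. So at least $\exp(-O(RL^2\log M))q^{k-1}$ tuples $z\in S_1\times\dots\times S_k$ have sum zero. Each gives a different solution $x_i=y+z_i/a_i$ of \eqref{eq} in $S$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We may assume that $\ee<\theta$ and that $N$ is large. Suppose that $A$ is $K_{s,t}$-free and
\[
|A|\ge\delta t^{1/s}N^{1-1/s},\qquad\delta=\exp\bigl(-(\log\log N)^{\theta-\ee}\bigr).
\]
We shall find a solution in distinct variables. Put $\Sigma=\sum|a_i|$ and choose a prime $q\in(\Sigma N,2\Sigma N]$. Reduction modulo $q$ creates no new solutions and no new coincidences between differences.

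By Lemma~\ref{codeg}, $A$ is $K$-flat with $K=4^s\Sigma\delta^{-s}=(\log N)^{o(1)}$. If $s\ge4$, then also $|A|\ge q^{7/10}$. Lemma~\ref{model} therefore applies with $\eta=(\log N)^{-1/5}$. It gives a measure $f$ with $q\|f\|_2^2\le2K$ and
\[
|T(f)-T(\mu)|\le(\log N)^{-1/(75k)+o(1)}.
\]
The set $S=\{x:f(x)\ge1/(2q)\}$ has $f(S)\ge1/2$, so $|S|\ge q/(8K)$ by Cauchy--Schwarz. Since $(\theta-\ee)(1/\theta+\ee)<1$, Theorem~\ref{dense} gives
\[
T(f)\ge2^{-k}\exp\bigl(-(\log8K)^{1/\theta+\ee}\bigr)=(\log N)^{-o(1)}.
\]
Hence $T(\mu)\ge(\log N)^{-o(1)}$.

By H\"older's inequality, the solutions with $x_i=x_j$ contribute to $T(\mu)$ the amount
\[
\frac1{|A|}\sum_\xi\wh\mu((a_i+a_j)\xi)\prod_{l\ne i,j}\wh\mu(a_l\xi)\le\frac1{|A|}\sum_\xi|\wh\mu(\xi)|^{k-2}.
\]
For $k=4$ the right side equals $q/|A|^2$. For $k\ge5$ it is at most $(2Kq/|A|^3)^{1/2}$, by Cauchy--Schwarz and \eqref{L4}. In both cases it is $O(N^{-1/5})$. So some solution has distinct variables. \qed

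\section{A construction of large $K_{2,t}$-free sets}

Assume that $a_1,\dots,a_{k-1}>0$, put $\Sigma=\sum|a_i|$, and call a set \emph{solution-free} if \eqref{eq} has only constant solutions in it. All constants may depend on the $a_i$. Behrend's sphere construction \cite{Beh} gives a solution-free subset of $[m]$ of size at least $m\exp(-C_0\sqrt{\log m})$.

Call $S\subseteq[n]$ \emph{$(n,K,E)$-good} if it is solution-free and $r_S(h)\le K|S|^2/n$ for all but at most $E$ nonzero integers $h$. We lower $K$ by placing random dilates of $S$ along a much shorter Behrend set.

\begin{lemma}\label{lift}
Let $S$ be $(n,K,E)$-good, with $n\ge2$ and $K\ge1$. Let $B\subseteq[m]$ be solution-free with $|B|\ge CK\log n$, where $C$ is large. Then there is an $(n',K',E')$-good set of size $|B||S|$, with
\[
n'=4\Sigma^2mn,\qquad K'=8\Sigma m/|B|,\qquad E'\ll m^2(E+n^2/|S|^2).
\]
\end{lemma}
\begin{proof}
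Choose a prime $q\in(\Sigma n,2\Sigma n]$ and independent uniform $\lambda_u\in G\setminus\{0\}$, for $u\in B$. Let $S_u\subseteq[q-1]$ represent $\lambda_uS$. With $Y=4\Sigma^2n$, put
\[
S'=\bigcup_{u\in B}\bigl((u-1)Y+S_u\bigr).
\]
Since $Y>\Sigma q$, a solution in $S'$ projects to a solution in $B$. It therefore lies in one piece, and is constant.

Put $\bar r=|S|^2/q$, and let $r_{u,v}(h)$ count the pairs in $S_u\times S_v$ with difference $h$ modulo $q$. For $u\ne v$,
\[
\E\sum_{h\in G}(r_{u,v}(h)-\bar r)^2=|S|^2+\frac{|S|^2(|S|-1)^2}{q-1}-\frac{|S|^4}q\le|S|^2.
\]
So, with probability at least $1/2$, at most $2m^2q^2/|S|^2$ triples $(u,v,h)$ with $u\ne v$ have $r_{u,v}(h)>2\bar r$.

For the diagonal terms, $r_{u,u}(h)=r_S(h/\lambda_u)$, where $r_S$ is read modulo $q$. Let $r^*$ be $r_S$ with its values at the exceptional differences set to zero. For $h\ne0$, the variables $r^*(h/\lambda_u)$ are independent, bounded by $2\Sigma K\bar r$, and of mean at most $\bar r$. By Chernoff's inequality, their sum exceeds $2|B|\bar r$ with probability at most $\exp(-|B|/(6\Sigma K))<1/(4q)$. Replacing $r_S$ by $r^*$ affects at most $mE$ residues $h$.

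Every difference in $S'$ has the form $(u-v)Y+h$ with $|h|<q$, and it determines $u-v$ and $h$. Thus some choice of dilates gives $r_{S'}\le2|B|\bar r\le K'|S'|^2/n'$ at all but $O(mE+m^2q^2/|S|^2)$ nonzero differences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Put $\ell=\log\log N$ and, for a large constant $C_1$, define
\[
b_0=C_0\sqrt{\log N},\qquad m_i=\lceil e^{2b_i+2\ell}\rceil,\qquad b_{i+1}=C_1\sqrt{b_i+\ell}.
\]
Let $j$ be the first index with $b_j\le4C_1\sqrt\ell$. For $i<j$ we have $b_{i+1}\le b_i/2$. Hence $j=O(\ell)$, and $\Pi=\prod_{i<j}4\Sigma^2m_i$ is $N^{o(1)}$.

Let $n_0=\lfloor N/\Pi\rfloor$. A Behrend set in $[n_0]$ is $(n_0,e^{b_0},0)$-good, by the trivial bound $r_S\le|S|$. Apply Lemma~\ref{lift} successively with Behrend sets $B_i\subseteq[m_i]$. This is permitted because $|B_i|\ge m_i^{2/3}\ge Ce^{b_i}\log N$, and step $i$ replaces $e^{b_i}$ by at most $e^{b_{i+1}}$. We reach an $(n,K,E)$-good set $S$ with
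\[
N/2\le n\le N,\qquad K=e^{b_j}=\exp(O(\sqrt\ell)),\qquad E\le N^{o(1)},\qquad|S|=N^{1-o(1)}.
\]

Keep each element of $S$ independently with probability $p$, where $p^2K|S|^2/n=t/100$. Since $t\le\sqrt N$, we have $p\le N^{-1/4+o(1)}$. For a nonexceptional $h\ne0$, the pairs with difference $h$ split into two matchings. The number kept from each is binomial with mean at most $t/100$, so it is at least $t/2$ with probability at most $(e/50)^{t/2}\le N^{-1.4}$. With high probability, therefore, every such $h$ has fewer than $t$ representations.

The expected number of kept pairs with an exceptional difference is at most $p^2|S|E=o(p|S|)$. Delete one element from each such pair. With high probability this leaves a solution-free, $K_{2,t}$-free set of size at least $p|S|/2\gg\sqrt{tN/K}$, as required.
\end{proof}

\end{document}
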